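\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}{Theorem}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\theoremstyle{definition}
\newtheorem{prb}{Problem}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\cP{{\mathcal P}}
\def\cD{{\mathcal D}}
\def\phi{\varphi}
\def\epsilon{\varepsilon}

\title{Folding of polygons: porisms, dense orbits, and equidistribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\keywords{Folding of polygons; porism; elliptic curve; Dixon mechanism; stationary measure}

\begin{abstract}
To fold a polygon is to reflect a vertex in the line through its two neighbors. By the Darboux porism, the quadrilaterals with given side lengths are either all periodic under foldings or all non-periodic.

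We determine what happens to $n$-gons for every $n \ge 5$, assuming only that adjacent sides have different lengths and that the polygon cannot be flattened. Every orbit of the folding group is finite or dense, and the only ergodic invariant measures are the volume and the finite orbits. Exactly one porism survives, and it is Dixon's mechanism. Apart from it there are finitely many periodic polygons.

For generic side lengths we prove a spectral gap, and give random folding rules under which every polygon equidistributes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Beyond the Darboux porism}
Let $P_1 \ldots P_n$ be a planar polygon, possibly self-intersecting, with side lengths $a_j = |P_{j-1}P_j|$. Indices are taken modulo $n$. The \emph{folding} $F_j$ replaces $P_j$ by its mirror image in the line $P_{j-1}P_{j+1}$. Throughout the article we assume that polygons with the side lengths $a$ exist and that
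\begin{equation}
\label{eqn:Ass}
a_j \ne a_{j+1} \text{ for all } j, \qquad a_1 \pm a_2 \pm \cdots \pm a_n \ne 0 \text{ for all signs.}
\end{equation}
The first condition gives $P_{j-1} \ne P_{j+1}$, so that foldings are always defined. The second says that no polygon lies on a line. The congruence classes of polygons then form a compact connected manifold $Q = Q(a)$ of dimension $d = n-3$. The group $\Gamma$ generated by the foldings acts on $Q$ and preserves a smooth probability measure $m$.

\begin{dfn}
A polygon is called \emph{periodic} if its $\Gamma$-orbit in $Q$ is finite.
\end{dfn}

For $n=4$ the space $Q$ is a circle on an elliptic curve, and the foldings act as reflections. This is the source of the porism of Darboux \cite{Dar79}: either all quadrilaterals in $Q$ are periodic, or all orbits are dense. Izmestiev \cite{Izm} parametrized the curve explicitly and expressed periodicity in terms of the side lengths.

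Our aim is to describe the orbits, the porisms, and the statistics of foldings for an arbitrary number of sides.

\subsection{Orbits and invariant measures}
There is one obvious way for a polygon to be periodic.

\begin{dfn}
A \emph{Dixon polygon} is a polygon with an even number of vertices which lie alternately on two perpendicular lines. The set of Dixon polygons in $Q$ is denoted by $\cD$.
\end{dfn}

Let $r_j$ be the coordinate of $P_j$ on its line. The folding $F_j$ changes the sign of $r_j$, so every Dixon polygon is periodic. We have $a_j^2 = r_{j-1}^2 + r_j^2$. Hence $\cD$ is empty unless $\sum (-1)^j a_j^2 = 0$, and it has dimension at most one. If no $r_j$ vanishes, the polygon flexes within $\cD$ by $r_j^2 \mapsto r_j^2 + (-1)^j t$. This is the first mechanism of Dixon \cite{Dix99}, and it gives a porism for every even $n$. It turns out to be the only porism for $n \ge 5$.

\begin{thm}
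\label{thm:Orbits}
Let $n \ge 5$, and let $a$ satisfy \eqref{eqn:Ass}.
\begin{enumerate}
\item The orbit of every non-periodic polygon is dense in $Q(a)$.
\item Besides the Dixon polygons, $Q(a)$ contains only finitely many periodic polygons.
\item If $a_1, \ldots, a_n$ are algebraically independent over $\mathbb Q$, then there are no periodic polygons.
\end{enumerate}
\end{thm}

\begin{thm}
\label{thm:Measures}
Let $n \ge 5$, and let $a$ satisfy \eqref{eqn:Ass}. The ergodic $\Gamma$-invariant probability measures on $Q(a)$ are $m$ and the uniform measures on finite orbits.
\end{thm}

Some condition on adjacent sides is necessary: in an equilateral polygon the foldings merely permute the side vectors. Theorems \ref{thm:Orbits} and \ref{thm:Measures} are proved in Sections \ref{sec:Closed} and \ref{sec:Periodic}.

\subsection{Random foldings}
Let $\mu_0$ be the uniform measure on $\{F_1, \ldots, F_n\}$. By Theorem \ref{thm:Measures} and the ergodic theorem, $m$-almost every polygon equidistributes under independent foldings with the law $\mu_0$. In the absence of periodic polygons, correlations decay exponentially.

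\begin{thm}
\label{thm:Gap}
Let $n \ge 5$, let $a$ satisfy \eqref{eqn:Ass}, and assume that $Q(a)$ contains no periodic polygons. Then the operator $f \mapsto \frac1n \sum_j f \circ F_j$ has norm less than $1$ on the space of functions in $L^2(Q,m)$ with zero mean.
\end{thm}

To reach \emph{every} initial polygon we modify the rule on rare occasions. Let $\mu_1$ be the uniform measure on $\{F_1, F_2, F_3\}$, and put
\[
\mu_{p,K} = (1-p)\mu_0 + p\,\mu_1^{*K}.
\]
That is, with a small probability $p$ one step consists of $K$ random foldings at three consecutive vertices. A probability measure $\nu$ is \emph{$\mu$-stationary} if $\nu = \sum_g \mu(g)\, g_*\nu$.

\begin{thm}
\label{thm:Equi}
Let $n \ge 6$, and let $a_1, \ldots, a_n$ be algebraically independent over $\mathbb Q$. Number the sides so that $a_1 + a_4 < a_5 + \cdots + a_n$, which is always possible. Then for all sufficiently small $p > 0$ and all $K \ge K_0(a,p)$ the only $\mu_{p,K}$-stationary measure on $Q(a)$ is $m$. Consequently, if $h_1, h_2, \ldots$ are independent with the law $\mu_{p,K}$, then for every polygon $x$ almost surely
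\[
\frac1N \sum_{l=1}^N \delta_{h_l \cdots h_1 x} \to m.
\]
\end{thm}

These theorems are proved in Sections \ref{sec:Planes} and \ref{sec:Random}. We do not know whether Theorem \ref{thm:Equi} holds for $p=0$.

\subsection{Earlier work}
Benoist and Hulin \cite{BH04} studied the motion in the plane of a repeatedly folded quadrilateral. Oriented pentagons form the real part of a K3 surface. Cantat and Dujardin \cite{CD1, CD2} treated their foldings within a general theory of stationary measures, invariant measures, and finite orbits on complex surfaces. For $n=5$ our theorems overlap largely with theirs, and what we add is the explicit form of the hypotheses. They point out that $n$-gons lead to Calabi--Yau varieties of dimension $n-3$, and name higher dimensions as an important challenge \cite[Section 1.2 and Remark 5.2]{CD2}. We know of no earlier results of this kind for $n \ge 6$.

Replacing twist maps by the flows they generate is a method of Goldman \cite{Gol97} and of Previte and Xia \cite{PX00}. Finite orbits were linked with torsion values of sections by Corvaja, Tsimerman, and Zannier \cite{CTZ}. Spectral gaps were derived from expansion of covectors by DeWitt and Dolgopyat \cite{DD}, and random walks designed to be expanding appear in \cite{Pot}.

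Three deep results are used without proof and are stated where they are needed. Theorem \ref{thm:Orbits}(2) relies on the relative Manin--Mumford theorem \cite{GH}. Theorem \ref{thm:Equi} relies on the stiffness theorems of \cite{CD1} and \cite{BEFR}.

\section{The space of polygons and the Darboux twists}
\label{sec:Twists}

\subsection{Notation}
From now on $n \ge 5$. We view the sides $e_j = P_j - P_{j-1} = a_j \exp(i\theta_j)$ as complex numbers and write $e \times e' = \operatorname{Im}(\bar e e')$. Put
\[
\cP = \Big\{ (e_1, \ldots, e_n) : |e_j| = a_j,\ \sum e_j = 0 \Big\}.
\]
By \eqref{eqn:Ass} this is a smooth real algebraic set of dimension $n-2$, on which $O(2)$ acts freely, and $Q = \cP/O(2)$. For any side lengths, the space of polygons up to congruence is connected \cite{LW95}. We identify subsets of $Q$ and measures on $Q$ with $O(2)$-invariant subsets and measures on $\cP$.

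An $O(2)$-invariant real algebraic subset of $\cP$ different from $\cP$ is called \emph{thin}. Since $Q$ is connected, thin sets have dimension less than $n-2$. A \emph{Nash} map is one that is analytic and semialgebraic.

With $S = e_j + e_{j+1}$, the folding $F_j$ replaces $e_j$ and $e_{j+1}$ by $S\bar e_j/\bar S$ and $S \bar e_{j+1}/\bar S$. It is a biregular involution of $\cP$ commuting with $O(2)$. It preserves $\arg S$ and changes the sign of $\theta_{j+1} - \theta_j$, so it changes the sign of $d\theta_j \wedge d\theta_{j+1}$. Therefore it preserves the measure $d\theta_1 \cdots d\theta_n / d(\sum e_j)$ on $\cP$. Normalized, this is the measure $m$.

\subsection{Chains of three sides}
The \emph{$j$-th chain} of a polygon is $(e_{j-1}, e_j, e_{j+1})$. Let $D$ be its sum, and put
\begin{gather*}
u_j = |D|^2 = |P_{j-2}P_{j+1}|^2, \qquad T_j = (F_j F_{j-1})^2,\\
X_j = (e_j \times e_{j+1}) \frac{\partial}{\partial \theta_{j-1}} + (e_{j+1} \times e_{j-1}) \frac{\partial}{\partial \theta_j} + (e_{j-1} \times e_j) \frac{\partial}{\partial \theta_{j+1}}.
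\end{gather*}
The contraction of $d\theta_{j-1} \wedge d\theta_j \wedge d\theta_{j+1}$ with $X_j$ is $d\operatorname{Re} D \wedge d \operatorname{Im} D$. Hence the flow of $X_j$ preserves $D$ and $m$, the foldings $F_{j-1}$ and $F_j$ send $X_j$ to $-X_j$, and $T_j$ preserves $X_j$. The field $X_j$ is $O(2)$-invariant and vanishes only where the $j$-th chain is collinear. Both $T_j$ and $X_j$ move only the vertices $P_{j-1}$ and $P_j$.

The values $0$ and $(a_{j-1} \pm a_j \pm a_{j+1})^2$ of $u_j$ are called \emph{singular}, the others \emph{regular}.

\begin{lem}
\label{lem:Twist}
On every interval of regular values there are analytic functions $\omega_j > 0$ and $\rho_j$, the latter with values in $\R/\Z$, such that the trajectories of $Y_j = \omega_j(u_j) X_j$ are closed with period $1$ and
\[
T_j = \exp(\rho_j(u_j) Y_j).
\]
The function $\rho_j$ is not constant on any such interval. If $u_j$ is singular and non-zero, and the chain is not collinear, then its $T_j$-orbit is infinite.
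\end{lem}
\begin{proof}
Chains up to rotation form a torus with the coordinates $\phi_1 = \theta_j - \theta_{j-1}$ and $\phi_2 = \theta_{j+1} - \theta_j$. For $D \ne 0$, the chains with the sum $D$ are identified with a level set of $u_j$ on this torus. That level set is a space of oriented quadrilaterals, so it is connected or has two components which are mirror images. A regular level consists of one or two closed trajectories of $X_j$. Being a square, $T_j$ preserves each of them and acts on it by a time shift. The mirror symmetry preserves $X_j$ and commutes with $T_j$, so the period and the shift depend only on $u_j$. This defines $\omega_j$ and $\rho_j$.

The critical points of $u_j$ with $u_j \ne 0$ are collinear chains. Write the sides of such a chain as real numbers $b_1, b_2, b_3$ with a positive sum. If none or two of them are negative, the chain is the unique maximum or the unique minimum of $u_j$. If exactly one is negative, the chain is a non-degenerate saddle, because the Hessian has the determinant $4b_1b_2b_3(b_1+b_2+b_3)$. Saddles exist: give the negative sign to a shortest side. So every interval of regular values has a saddle value as an endpoint.

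A collinear chain is fixed by $F_{j-1}$ and $F_j$, and their differentials are
\[
(\phi_1, \phi_2) \mapsto \Big({-\phi_1},\ \phi_2 + \frac{2b_1\phi_1}{b_1+b_2}\Big), \qquad
(\phi_1, \phi_2) \mapsto \Big(\phi_1 + \frac{2b_3\phi_2}{b_2+b_3},\ -\phi_2\Big).
\]
The product has determinant $1$ and trace $4\kappa - 2$, where
\[
\kappa = \frac{b_1b_3}{(b_1+b_2)(b_2+b_3)}, \qquad \kappa(\kappa-1) = -\frac{b_1b_2b_3(b_1+b_2+b_3)}{(b_1+b_2)^2(b_2+b_3)^2}.
\]
Thus a saddle is a hyperbolic fixed point of $T_j$ with positive eigenvalues; compare \cite[Section 5.1]{Izm}.

A level through a saddle is connected, as it contains a point fixed by the mirror symmetry. So it consists of saddles and separatrices. The map $T_j$ preserves every separatrix and shifts it by a finite time, which is non-zero by hyperbolicity. This proves the last claim. On nearby regular levels the time shift can be chosen bounded, as one sees in a flow box along the separatrix, while the period tends to infinity. Hence $\rho_j \to 0$ at a saddle value. If $\rho_j$ were constant on an interval, $T_j$ would be the identity on an open set and thus everywhere, contradicting hyperbolicity.
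\end{proof}

Differentiating, we get for regular $u_j$ and every tangent vector $v$
\begin{equation}
\label{eqn:Shear}
dT_j^N(v) = d\exp(sY_j)(v)\big|_{s = N\rho_j} + N \rho_j'\, du_j(v)\, Y_j.
\end{equation}
The first summand is bounded in $N$, because $s$ runs over a circle.

A value of $u_j$ is called \emph{resonant} if it is singular or $\rho_j$ is rational at it. There are countably many resonant values, and they depend only on $a_{j-1}, a_j, a_{j+1}$. At a periodic polygon all $u_j$ are resonant.

\begin{cor}
\label{cor:Flow}
Let $Z \subset \cP$ be closed and $T_j$-invariant, and let $x \in Z$. Then $Z$ contains the $X_j$-trajectory of $x$ in each of the following cases.
\begin{enumerate}
\item The value $u_j(x)$ is not resonant.
\item The value $u_j(x)$ is regular, and $x$ is a limit of points of $Z$ with $u_j \ne u_j(x)$.
\end{enumerate}
A finite $T_j$-invariant measure that vanishes on all level sets of $u_j$ is invariant under the flow of $X_j$.
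\end{cor}
\begin{proof}
The first case and the claim about measures follow from the equidistribution of irrational rotations. For every $q \ge 1$ the zeros of $q\rho_j$ are isolated. So in the second case the order of $\rho_j$ in $\R/\Z$ tends to infinity along the approximating points, and their $T_j$-orbits accumulate on the whole trajectory of $x$.
\end{proof}

\subsection{Interaction of different chains}
\begin{lem}
\label{lem:Vary}
Consider an infinite set of polygons which differ only in the vertices $P_{j-1}$ and $P_j$. Then each of these two vertices takes infinitely many positions, and the following functions take infinitely many values:
\begin{enumerate}
\item $u_{j+2}$ and $u_{j-2}$;
\item $u_{j+1}$, unless $P_{j-2} = P_{j+2}$, and $u_{j-1}$, unless $P_{j-3} = P_{j+1}$;
\item $|P_{j-1}P_{j+1}|$, unless $u_j = 0$.
\end{enumerate}
\end{lem}
\begin{proof}
Either of the two vertices determines the other up to two choices, because $P_{j-2} \ne P_j$ and $P_{j-1} \ne P_{j+1}$. They run over circles centered at $P_{j-2}$ and $P_{j+1}$, respectively. Each listed function measures the distance from one of them to a fixed vertex that is not the center of its circle.
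\end{proof}

Call the vertex $P_j$ \emph{straight} if $e_j \times e_{j+1} = 0$.

\begin{lem}
\label{lem:Span}
At a polygon with at most one straight vertex, the fields $X_1, \ldots, X_n$ span the tangent space of $\cP$. The remaining polygons form a thin set of codimension at least two.
\end{lem}
\begin{proof}
Assume that $P_1, \ldots, P_{n-1}$ are not straight. For $2 \le j \le n-1$ the last non-zero component of $X_j$ is the $(j+1)$-st. So these $n-2$ vectors are independent.

Making two given vertices straight defines a union of subtori of codimension two in the torus of all $(\theta_1, \ldots, \theta_n)$. Along them the sides are grouped into collinear blocks. At a closed polygon the sums of the blocks span the plane, since otherwise $a_1 \pm \cdots \pm a_n = 0$ for some signs. Thus $\sum e_j = 0$ cuts the subtori transversally.
\end{proof}

In particular, no $X_j$ vanishes identically. The equality $P_{j-2} = P_{j+2}$ is impossible for $n=5$. For $n \ge 6$ it does not hold identically, because $X_{j-2}$ moves $P_{j-2}$ but not $P_{j+2}$. So Lemma \ref{lem:Vary} shows that the level sets of $u_j$ and the zero sets of $X_j u_{j \pm 1}$ are thin.

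\begin{prp}
\label{prp:Volume}
A finite measure on $Q$ that is invariant under all $T_j$ and vanishes on thin sets is a multiple of $m$. In particular, every function in $L^2(Q,m)$ that is invariant under all $T_j$ is constant, and $m$ is ergodic.
\end{prp}
\begin{proof}
By Corollary \ref{cor:Flow} the measure is invariant under the flows of all $X_j$. Its density with respect to $m$, viewed as a distribution, is therefore annihilated by all $X_j$. By Lemma \ref{lem:Span} it is constant on a connected open subset of $Q$ with a thin complement.
\end{proof}

\begin{lem}
\label{lem:Regular}
Every $\Gamma$-orbit contains a polygon at which some $u_j$ is regular.
\end{lem}
\begin{proof}
First we find a polygon in the orbit and an index $j$ such that the $j$-th chain is not collinear and $u_j \ne 0$. Let $P_1$ be a vertex which is not straight. Then the chains $(e_0, e_1, e_2)$ and $(e_1, e_2, e_3)$ are not collinear. If both have sum zero, apply $F_2$. As $e_2 + e_3 = -e_1$, it replaces $e_2$ by its mirror image $e_2'$ with respect to the direction of $e_1$. The chain $(e_0, e_1, e_2')$ is not collinear and has the sum $e_2' - e_2 \ne 0$.

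If the value $u_j$ so obtained is singular, the $T_j$-orbit is infinite by Lemma \ref{lem:Twist}. By Lemma \ref{lem:Vary}, $u_{j+2}$ takes infinitely many values on this orbit, and among them a regular one.
\end{proof}

\section{Dixon polygons}
\label{sec:Dixon}
The flows $X_j$ give no information about a family of polygons along which all functions $u_j \circ \gamma$, $\gamma \in \Gamma$, are constant. Here we find all such families.

\begin{lem}
\label{lem:Chain}
Let $P_0(t), \ldots, P_l(t)$, $l \ge 4$, be a Nash family of open chains, not all congruent, with constant side lengths of which adjacent ones are different. Assume that all distances $|P_jP_{j+3}|$ are constant, and that they are also constant after folding any one inner vertex. Then none of the distances $|P_jP_{j+2}|$ is constant, and $P_j$, $P_{j+2}$, $P_{j+4}$ are collinear for all $j$ and $t$.
\end{lem}
\begin{proof}
The quadrilateral $P_jP_{j+1}P_{j+2}P_{j+3}$ has constant sides and non-zero diagonals. If one diagonal is constant, so is the other. Hence either all $|P_jP_{j+2}|$ are constant or none is, and the former would make all the chains congruent.

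It suffices to treat $j=0$. Put $S = e_1 + e_2$, $S' = e_3 + e_4$, and
\[
f = \frac{e_1 \times e_2}{|S|^2}, \qquad f' = \frac{e_3 \times e_4}{|S'|^2}.
\]
Folding $P_1$ changes $|P_1P_4|^2$ by four times the product of the signed distances of $P_1$ and $P_4$ from the line $P_0P_2$. This and the symmetric remark about $P_3$ show that
\[
f \cdot (S \times S') = c, \qquad f' \cdot (S \times S') = c'
\]
for some constants $c$ and $c'$.

Write $e_j = a_j z_j$, $\bar e_j = a_j z_j^{-1}$, and rotate the chains so that $z_1 = 1$. The functions $z_2, z_3, z_4$ are algebraic in $t$, so they are meromorphic on a compact Riemann surface. As $z_2$ is not constant, there is a point $p$ of this surface with $z_2(p) = 1$. At $p$ we have $f = 0$ and $S = \bar S = a_1 + a_2$. Since
\[
(S + a_3z_3)(\bar S + a_3 z_3^{-1}) = |P_0P_3|^2
\]
is constant, $z_3(p) \notin \{0, \infty\}$.

We claim that $S \times S' = (\bar S S' - S \bar S')/2i$ is finite at $p$. This is clear if $z_4(p) \notin \{0,\infty\}$. Otherwise $w = z_4/z_3$ has a zero or a pole at $p$, and
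\[
f' = \frac{1}{2i} \cdot \frac{a_3a_4(w - w^{-1})}{a_3^2 + a_4^2 + a_3a_4(w + w^{-1})}
\]
takes the value $\pm 1/2i$ there. Then $S \times S' = c'/f'$ is finite again.

Evaluation at $p$ now gives $c = 0$. Since $f$ does not vanish identically, $S \times S'$ does.
\end{proof}

\begin{lem}
\label{lem:Perp}
Assume that $P_j$, $P_{j+2}$, $P_{j+4}$ are collinear for all $j$ in a polygon $x$ and in each of the polygons $F_1x, \ldots, F_nx$. Then $x$ is a Dixon polygon.
\end{lem}
\begin{proof}
As $P_j \ne P_{j+2}$, the vertices $P_0, P_2, P_4, \ldots$ lie on a line $\ell$, and $P_1, P_3, \ldots$ lie on a line $\ell'$. By \eqref{eqn:Ass} we have $\ell \ne \ell'$, so $n$ is even. Some odd vertex, say $P_1$, is not on $\ell$. Its mirror image in $\ell$ lies on the line $P_3P_5 = \ell'$. Hence $\ell' \perp \ell$.
\end{proof}

\begin{cor}
\label{cor:Dixon}
A Nash arc in $\cP$ that is not contained in one congruence class, and along which all functions $u_j \circ \gamma$ are constant, consists of Dixon polygons.
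\end{cor}
\begin{proof}
Apply Lemma \ref{lem:Chain} to the chains $P_j, \ldots, P_{j+n-1}$ of the arc and of its images under the foldings. Then apply Lemma \ref{lem:Perp}.
\end{proof}

\section{Closed invariant sets and invariant measures}
\label{sec:Closed}

\begin{lem}
\label{lem:Arc}
Let $Z \subset Q$ be closed and $\Gamma$-invariant. If $Z$ contains an analytic arc on which some $u_j$ is not constant, then $Z = Q$.
\end{lem}
\begin{proof}
Call an analytic map $\psi$ from a connected manifold to $\cP$ a \emph{patch} if its image lies in $Z$. If $u_l \circ \psi$ is not constant, then it is non-resonant on a dense set. By Corollary \ref{cor:Flow}, the map
\[
(y,t) \mapsto \exp(tX_l)\,\psi(y)
\]
is then again a patch. We call it the extension of $\psi$ by $X_l$. Functions that are non-constant on $\psi$ remain so on the extension. By Lemma \ref{lem:Vary}, the functions $u_{l \pm 2}$ and the angle at $P_l$ are non-constant on the extension as well.

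Starting with the given arc, we reach a patch on which $u_j, u_{j+2}, u_{j+4}, \ldots$ are non-constant. If $n$ is odd, these are all the $u_l$. If $n$ is even, extend by $X_{j-2}$, so that $P_{j-2} \ne P_{j+2}$ on an open dense part of the patch. A further extension by $X_j$ makes $u_{j+1}$ non-constant, and then we reach all the remaining indices.

Now extend by $X_1, \ldots, X_n$. All angles become non-constant, so the patch contains a polygon without straight vertices. Extend by $X_1, \ldots, X_n$ once more. By Lemma \ref{lem:Span} the resulting map is a submersion at some point. Hence $Z$ has interior points. By Proposition \ref{prp:Volume} it has full measure, and so $Z = Q$.
\end{proof}

\begin{prp}
\label{prp:Closed}
If $Z \ne Q$ is a closed $\Gamma$-invariant subset, then $Z \setminus \cD$ is finite. In particular, $Z$ consists of periodic polygons.
\end{prp}
\begin{proof}
Assume first that $Z$ lies in a thin set. Its Zariski closure $\bar Z$ is thin and $\Gamma$-invariant. By Lemma \ref{lem:Arc}, all functions $u_j \circ \gamma$ are constant along every analytic arc in $\bar Z$. If the semialgebraic set $\bar Z \setminus \cD$ contained infinitely many congruence classes, it would contain a Nash arc contradicting Corollary \ref{cor:Dixon}.

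Assume now that $Z$ lies in no thin set. By compactness there is $x \in Z$ such that no neighborhood of $x$ in $Z$ lies in a thin set. All points of the orbit of $x$ have this property. By Lemma \ref{lem:Regular} we may therefore assume that some $u_j(x)$ is regular. The level sets of $u_j$ are thin, so Corollary \ref{cor:Flow}(2) applies and $Z$ contains the $X_j$-trajectory of $x$. On this trajectory $u_{j+2}$ is not constant. Lemma \ref{lem:Arc} gives $Z = Q$, a contradiction.
\end{proof}

Applied to the closure of an orbit, this proves Theorem \ref{thm:Orbits}(1).

\begin{lem}
\label{lem:Thin}
A $\mu_0$-stationary measure $\nu$ that vanishes on the set of periodic polygons vanishes on all thin sets.
\end{lem}
\begin{proof}
Suppose it does not. Consider the irreducible algebraic subsets of $\cP$ of positive measure that have the least possible dimension. Any two of them meet in a null set. So the largest of their measures is attained, and only by finitely many of them. If $W$ is one of these, then $\nu(W) = \frac1n \sum \nu(F_jW)$ shows that all $F_jW$ are among them too. Their union is a thin $\Gamma$-invariant set of positive measure. By Proposition \ref{prp:Closed} it consists of periodic polygons.
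\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Measures}]
An ergodic invariant measure that charges the set of periodic polygons is concentrated on one finite orbit. Any other one vanishes on thin sets by Lemma \ref{lem:Thin}, and equals $m$ by Proposition \ref{prp:Volume}.
\end{proof}

\section{Periodic polygons}
\label{sec:Periodic}

\subsection{Finiteness}
\begin{thm}[Gao--Habegger {\cite[Theorem 1.1]{GH}}]
\label{thm:GH}
Let $\mathcal A \to W$ be an abelian scheme of relative dimension $g$ over a smooth irreducible complex quasi-projective variety, and let $\sigma$ be a section. Assume that on the geometric generic fiber $\sigma$ lies in no proper algebraic subgroup. If the points of $W$ at which $\sigma$ is torsion are Zariski dense, then $\dim W \ge g$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:Orbits}(2)]
By Proposition \ref{prp:Closed} it suffices to show that periodic polygons are not dense. Suppose they are.

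The complexified level curves of $u_3$ in the space of chains form a pencil of curves of genus one, on which $T_3$ acts by translations \cite[Theorem 2 and Section 5.2]{Izm}. Passing to Jacobians, we obtain an elliptic scheme $\mathcal E$ over a Zariski open set $U \subset \C$ and a section $\tau$. The formula for the Jacobi modulus in \cite[Theorem 2]{Izm} shows that the $j$-invariant of $\mathcal E$ is not constant. By Lemma \ref{lem:Twist} the section $\tau$ is not torsion. If $y$ is periodic and $u_3(y) \in U$, then $\tau(u_3(y))$ is torsion.

On an open dense subset of $\cP$ the value $u_1$ is regular, and $\rho_1'$, $du_1$, and $X_1u_3$ do not vanish. In this subset choose a point $x$ at which $\rho_1$ is rational, with denominator $q$. Put
\[
f_l = u_3 \circ T_1^{ql}, \qquad l = 0, \ldots, n-2.
\]
By \eqref{eqn:Shear} we have $df_l = du_3 + lc\, du_1$ at $x$, with $c \ne 0$. The covectors $du_1$ and $du_3$ are independent, because $X_1u_1 = 0 \ne X_1u_3$. Hence the rational functions $f_l$ are pairwise algebraically independent.

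Consider the irreducible component through $x$ of the complexification of $\cP$. Let $W$ be a smooth Zariski open subset of it that is mapped to $U$ by all $f_l$. Let $\mathcal A$ be the fiber product of the $n-1$ elliptic schemes $f_l^*\mathcal E$, with the section $\sigma = (\tau \circ f_l)_l$. The $j$-invariants of isogenous elliptic curves are algebraically dependent. So the factors of the geometric generic fiber are pairwise non-isogenous, and every abelian subvariety is a product of some of them. No component of $\sigma$ is torsion, hence $\sigma$ lies in no proper algebraic subgroup.

At every periodic polygon in $W$ the section $\sigma$ is torsion. These polygons are dense near $x$ in $\cP$, and therefore Zariski dense in $W$. Theorem \ref{thm:GH} gives $n-2 \ge n-1$, a contradiction.
\end{proof}

\subsection{Generic side lengths}
\begin{proof}[Proof of Theorem \ref{thm:Orbits}(3)]
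For every $N$, the pairs $(a,x)$ such that $a$ satisfies \eqref{eqn:Ass} and the orbit of $x$ has at most $N$ congruence classes form a semialgebraic set defined over $\mathbb Q$. Suppose that its projection contains a point $a$ with algebraically independent coordinates. Then the projection has interior points, and over some open box there is a Nash family $x(a)$ of periodic polygons.

Let one length $a_l$ vary while the others stay fixed. If $l \notin \{j-1, j, j+1\}$, then $u_j(\gamma x(a))$ is continuous and takes values in a fixed countable set of resonant values. So it is constant, for every $\gamma \in \Gamma$. Removing the $l$-th side from $\gamma x(a)$ gives a family of open chains which are not all congruent, since the distance $a_l$ between their ends varies. Lemma \ref{lem:Chain} applies to it.

Any four consecutive sides miss some $l$. Hence $P_j$, $P_{j+2}$, $P_{j+4}$ are collinear in all polygons $\gamma x(a)$, for all $j$. By Lemma \ref{lem:Perp} every $x(a)$ is a Dixon polygon. But $\sum (-1)^j a_j^2$ cannot vanish on an open box.
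\end{proof}

\section{The action on tangent planes}
\label{sec:Planes}

\subsection{Shears}
For $1 \le k \le d-1$ let $G_k$ be the bundle of $k$-dimensional planes tangent to $Q$. Fix a Riemannian metric on $Q$.

\begin{dfn}
The twist $T_j$ \emph{shears} a plane $\xi \subset T_xQ$ if $u_j(x)$ is regular, $\rho_j'(u_j(x)) \ne 0$, $du_j|_\xi \ne 0$, and $X_j \notin \xi$.
\end{dfn}

\begin{lem}
\label{lem:Shear}
If $T_j$ shears $\xi$, then the closure of the $T_j$-orbit of $\xi$ contains the plane
\[
\xi' = \R X_j + (\xi \cap \ker du_j) \subset T_xQ.
\]
The planes sheared by $T_j$ form a null set for every $T_j$-invariant probability measure on $G_k$.
\end{lem}
\begin{proof}
Use \eqref{eqn:Shear} along a sequence $N \to \infty$ with $N\rho_j \to 0$ in $\R/\Z$. The vectors of $\xi \cap \ker du_j$ tend to themselves, and the direction of any other vector of $\xi$ tends to that of $X_j$. This proves the first claim. Also by \eqref{eqn:Shear}, the angle between $X_j$ and $T_j^N\xi$ tends to zero as $N \to \infty$. So $\xi$ is not recurrent, and the second claim follows from Poincar\'e recurrence.
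\end{proof}

Call a polygon $x$ \emph{generic} if the following two conditions hold.
\begin{itemize}
\item At every point of the orbit of $x$ the fields $X_j$ span the tangent space, all $u_j$ are regular, and all $\rho_j'$ and $X_ju_{j\pm1}$ are non-zero.
\item The differentials of the functions $u_j \circ \gamma$ span $T_x^*Q$.
\end{itemize}
The non-generic polygons lie in a countable union of thin sets. For the first condition this was shown in Section \ref{sec:Twists}. For the second, suppose that the maximal rank of these differentials is less than $d$. Near a point of maximal rank, all $u_j \circ \gamma$ are functions of finitely many of them. Then through every point of an open set there passes an arc as in Corollary \ref{cor:Dixon}. This is impossible, since $\dim \cD \le 1$.

\begin{lem}
\label{lem:Irred}
Let $\xi \in G_k$ be a plane at a generic polygon $x$.
\begin{enumerate}
\item There are $\gamma$ and $j$ such that $T_j$ shears $\gamma\xi$.
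\item The closure of the $\Gamma$-orbit of $\xi$ contains a plane at $x$ that is sheared by $T_2$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that (1) fails. If $X_j \in \gamma\xi$, then $du_{j+1}$ does not vanish on $\gamma\xi$, and so $X_{j+1} \in \gamma\xi$. Continuing, we find that $\gamma\xi$ contains all the $X_l$, which contradicts $k < d$. Thus $X_j \notin \gamma\xi$, and $du_j$ vanishes on $\gamma\xi$, for all $\gamma$ and $j$. This contradicts $k > 0$.

For $y \in \Gamma x$, call the pair $(y,j)$ good if the orbit closure contains a plane $\zeta$ at $y$ that is sheared by $T_j$. By (1) a good pair exists. The plane $\zeta'$ of Lemma \ref{lem:Shear} contains $X_j$ and lies in $\ker du_j$. As $X_ju_{j+1}$ and $X_{j+1}u_j$ are non-zero, $T_{j+1}$ shears $\zeta'$. So $(y, j+1)$ is good. Since $F_j$ preserves $u_j$ and $\R X_j$, the pair $(F_jy, j)$ is good too. Hence all pairs are good.
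\end{proof}

\subsection{The spectral gap}
\begin{proof}[Proof of Theorem \ref{thm:Gap}]
The operator is an average of unitary involutions. If its norm is $1$, there are a sign and unit vectors $f_N$ with zero mean such that $\|f_N \circ F_j \mp f_N\| \to 0$ for all $j$. A weak limit of the $f_N$ is invariant under all $T_j$, so it is zero by Proposition \ref{prp:Volume}.

Therefore a subsequence has a microlocal defect measure \cite{Ger91}. This is a probability measure $\eta$ on the cosphere bundle of $Q$ such that $\langle Af_N, f_N\rangle$ converges to the $\eta$-integral of the principal symbol of $A$, for every classical pseudodifferential operator $A$ of order zero. Conjugation of $A$ by $F_j$ composes the symbol with the lift of $F_j$. Hence $\eta$ is $\Gamma$-invariant.

Taking kernels of covectors, we get an invariant probability measure on $G_{d-1}$. By Theorem \ref{thm:Measures} it projects to $m$, so almost every plane lies at a generic polygon. By Lemma \ref{lem:Shear}, for almost every $\xi$ no plane $\gamma\xi$ is sheared by any $T_j$. This contradicts Lemma \ref{lem:Irred}(1).
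\end{proof}

\section{Random foldings}
\label{sec:Random}
In this section $n \ge 6$ and the $a_j$ are algebraically independent, so that there are no periodic polygons. The sum of $(a_5 + \cdots + a_n) - (a_1 + a_4)$ over all cyclic renumberings is $(n-6)\sum a_j \ge 0$, and no summand is zero. This justifies the numbering in Theorem \ref{thm:Equi}.

Let $c(g,\xi)$ be the logarithm of the Jacobian of $g$ on the plane $\xi$. The \emph{drift} of a $\mu$-stationary measure $\eta$ on $G_k$ is $\iint c\, d\mu\, d\eta$. We will show that all drifts for $\mu_{p,K}$ are positive, in order to apply the following theorem.

\begin{thm}[Brown--Eskin--Filip--Rodriguez Hertz {\cite[Section 1.1]{BEFR}}]
\label{thm:BEFR}
Let $\mu$ be a finitely supported probability measure on the group of smooth diffeomorphisms of a compact connected manifold, and let $\nu$ be an ergodic stationary measure. Assume that there is no invariant $\nu$-measurable subbundle of the tangent bundle on which the sum of the Lyapunov exponents is negative. Then $\nu$ is invariant.
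\end{thm}

The twists alone do not provide enough expansion, as $T_j^N$ expands only linearly at regular levels but contracts exponentially along separatrices. Exponential expansion will come from pentagons.

Denote by $g_N$ a random element with the law $\mu_1^{*N}$. We use the following standard fact.
\begin{itemize}
\item[($*$)] If all $\mu_1$-stationary measures on a compact invariant subset of $G_k$ have drift greater than $\lambda$, then $\E\, c(g_N, \xi) \ge \lambda N$ for all $\xi$ in this subset and all large $N$.
\end{itemize}
Indeed, otherwise the Ces\`aro averages of the walks started at the violating planes accumulate at a stationary measure with drift at most $\lambda$.

\subsection{Pentagons inside a polygon}
The group $H$ generated by $F_1, F_2, F_3$ preserves $r = |P_0P_4|$. Let $\Theta$ be the finite set of the numbers
\[
0, \quad a_1, \ldots, a_4, \quad |a_1 \pm \cdots \pm a_4|, \quad |a_5 \pm \cdots \pm a_n|.
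\]
Send a polygon with $r \notin \Theta$ to the congruence class of the chain $(e_5, \ldots, e_n)$. This defines a proper $H$-invariant submersion $\pi$ onto a manifold of dimension $d-2$. Its fibers are the surfaces $M_r$ of oriented pentagons with the sides $a_1, \ldots, a_4, r$. The group $H$ preserves a smooth area measure on $M_r$, constructed in the same way as $m$. Put $V = \ker d\pi$. The fields $X_2$ and $X_3$ lie in $V$.

For $r \notin \Theta$, the surface $M_r$ is a totally real surface in a K3 surface, to which the foldings extend as automorphisms \cite[Section 5]{CD2}. The maps $T_2$ and $T_3$ have infinite order and preserve the fibers of two different fibrations of genus one, given by the positions of $P_3$ and of $P_1$. So $H$ is non-elementary \cite[Section 1.3]{CD2}, and the next theorem applies.

\begin{thm}[Cantat--Dujardin \cite{CD1}, see {\cite[Section 1.4]{CD2}}]
\label{thm:CD}
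Let $H$ be a non-elementary group of automorphisms of a compact complex surface, and let $\mu$ be a probability measure whose support is finite and generates $H$. Let $M$ be an invariant smooth totally real surface with an invariant area form. Then every $\mu$-stationary measure on $M$ that vanishes on all proper Zariski closed subsets is invariant.
\end{thm}

\begin{prp}
\label{prp:Pentagon}
Let $r \notin \Theta$. Every $\mu_1$-stationary measure on the bundle of lines tangent to $M_r$ has non-negative drift. If $H$ has no finite orbit in $M_r$, the drift is positive.
\end{prp}
\begin{proof}
The values of $u_2$ and $u_3$ determine $P_3$ and $P_1$, and then $P_2$, up to finitely many choices. So on every arc in $M_r$ one of these functions is non-constant. By Corollary \ref{cor:Flow}, a closed $H$-invariant set containing an arc contains uncountably many disjoint circles. Therefore no real algebraic curve in $M_r$ is $H$-invariant.

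Let $\eta$ be an ergodic stationary measure on the bundle of lines, and let $\nu$ be its projection to $M_r$. By the argument of Lemma \ref{lem:Thin}, either $\nu$ is the uniform measure on a finite orbit, or it vanishes on all algebraic curves. By Theorem \ref{thm:CD} it is invariant in both cases.

Since the area is preserved, the Lyapunov exponents of $\nu$ are $\pm\lambda$, and the drift of $\eta$ is one of them. Suppose the drift is negative. Then $\eta$-almost every line is the stable line for almost every sequence of foldings. Hence $\eta$ is the lift of $\nu$ by an invariant line field, and so it is invariant. But an invariant measure has zero drift, because $c(F_j, F_j\xi) = -c(F_j, \xi)$. This contradiction proves the first claim.

Suppose the drift is zero. Then $\lambda = 0$, and all three Lyapunov exponents of $\eta$ on the bundle of lines vanish. By the invariance principle \cite{Cra90}, a stationary measure without negative exponents is invariant. Assume that there are no finite orbits, so that $\nu$ vanishes on curves. At $\nu$-almost every point, $u_2$ and $u_3$ are regular, $\rho_2'$ and $\rho_3'$ are non-zero, and $du_2$, $du_3$ are independent on $V$. Every line in $V$ at such a point is sheared by $T_2$ or by $T_3$. This contradicts Lemma \ref{lem:Shear}.
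\end{proof}

\begin{lem}
\label{lem:Fiber}
The function $r$ takes on $Q$ a value $r_0 \notin \Theta$ such that $H$ has no finite orbit in $M_{r_0}$.
\end{lem}
\begin{proof}
The values of $r$ fill an interval, of positive length by \eqref{eqn:Ass}. Its upper end is $\min(a_1 + \cdots + a_4,\ a_5 + \cdots + a_n)$, which is greater than $a_1 + a_4$. Suppose that finite orbits exist for uncountably many $r > a_1 + a_4$. As in the proof of Theorem \ref{thm:Orbits}(3), we obtain a Nash family of chains $P_0 \ldots P_4$ with finite $H$-orbits, parametrized by such $r$. The functions $u_2 \circ \gamma$ and $u_3 \circ \gamma$, $\gamma \in H$, are constant along it.

By Lemma \ref{lem:Chain}, both $P_2$ and its mirror image in the line $P_1P_3$ lie on the line $P_0P_4$. These two points are distinct for most $r$, since $|P_1P_3|$ is not constant. Hence $P_1P_3 \perp P_0P_4$. Projecting the chain to the line $P_0P_4$ gives $r \le a_1 + a_4$, a contradiction.
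\end{proof}

\subsection{Planes of arbitrary dimension}
Fix $k$ with $1 \le k \le d-1$. Long runs of $\mu_1$ lose almost nothing away from $\Theta$, and gain linearly on an open set.

\begin{lem}
\label{lem:NoLoss}
Let $t, \epsilon > 0$. For all large $N$ we have $\E\, c(g_N, \xi) \ge -\epsilon N$ for all $\xi \in G_k$ at polygons with $\operatorname{dist}(r, \Theta) \ge t$.
\end{lem}
\begin{proof}
By ($*$) it suffices to show that every ergodic $\mu_1$-stationary measure on this set of planes has non-negative drift. Such a measure lies over one fiber of $\pi$, and the dimension of $\xi \cap V$ is almost surely constant. Let $\psi(\xi)$ be the logarithm of the Jacobian of $d\pi \colon \xi/(\xi \cap V) \to d\pi(\xi)$. For $g \in H$ we have $d\pi \circ dg = d\pi$, and hence
\[
c(g,\xi) = c(g, \xi \cap V) + \psi(\xi) - \psi(g\xi).
\]
The difference $\psi(\xi) - \psi(g\xi)$ is a bounded coboundary, so it has zero mean. If $\xi \cap V$ is $0$ or $V$, the first summand has zero mean too, by preservation of area. If $\xi \cap V$ is a line, Proposition \ref{prp:Pentagon} applies.
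\end{proof}

\begin{lem}
\label{lem:Gain}
There are $\delta > 0$ and an open set $U \subset G_k$ such that finitely many $\Gamma$-translates of $U$ cover $G_k$, and $\E\, c(g_N, \xi) \ge \delta N$ for all $\xi \in U$ and all large $N$.
\end{lem}
\begin{proof}
We begin with vectors. Take a fiber of $\pi$ with $r = r_0$ as in Lemma \ref{lem:Fiber}. By Proposition \ref{prp:Pentagon} and ($*$), there is $N_0$ such that
\begin{equation}
\label{eqn:Expand}
\E \log \frac{\|dg_{N_0} v\|}{\|v\|} > 1
\end{equation}
for all non-zero $v \in V$ along this fiber. By continuity there are a small coordinate ball $B$ in the base and $\beta > 0$ such that \eqref{eqn:Expand} holds for all non-zero $v$ over $B$ with $|d\pi(v)| \le \beta\|v\|$.

Call a non-zero vector $v$ over $B$ \emph{steep} if $|d\pi(v)| < \beta e^{-L}\|v\|$, where $L$ is a large constant. For such $v$, follow one trajectory of the walk and put $Z_l = \log(\|dg_{lN_0}v\|/\|v\|)$. The increments of $Z_l$ are bounded. Since $d\pi(v)$ does not change, their conditional means exceed $1$ as long as $Z_l \ge -L$. By Azuma's inequality, the probability that $Z_l < l/2 - L$ for some $l$ tends to zero as $L \to \infty$, uniformly in $v$. Choosing $L$ large enough, we get $\E Z_l \ge l/4$ for all large $l$. Thus, with $\delta = 1/(10N_0)$,
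\begin{equation}
\label{eqn:Steep}
\E \log \frac{\|dg_N v\|}{\|v\|} \ge 2\delta N \quad \text{for all steep } v \text{ and all large } N.
\end{equation}

We pass to planes. Let $\alpha$ be a wedge product of $k-1$ differentials of coordinates on $B$. For $\zeta \in G_k$ over $B$, let $v(\zeta) \in \zeta$ be the contraction of a unit $k$-vector of $\zeta$ with $\pi^*\alpha$. It is defined up to sign. As $\pi^*\alpha$ is bounded and $H$-invariant, we have
\[
c(g,\zeta) \ge \log\|dg\, v(\zeta)\| - \mathrm{const} \qquad \text{for } g \in H.
\]
Call $\zeta$ steep if $v(\zeta)$ is steep for some choice of $\alpha$. By \eqref{eqn:Steep}, a steep plane has a neighborhood on which $\E\, c(g_N, \cdot) \ge \delta N$ for all large $N$.

We claim that every orbit closure in $G_k$ contains a steep plane. By Theorem \ref{thm:Orbits} it projects onto $Q$. By Lemma \ref{lem:Irred}(2) it contains a plane $\xi$ sheared by $T_2$ at a generic polygon over $B$. There $X_3u_2 \ne 0$, so $V \cap \ker du_2 = \R X_2$. Hence $d\pi$ is injective on the $(k-1)$-dimensional space $\xi \cap \ker du_2$. Choose $\alpha$ such that $\pi^*\alpha$ does not vanish on this space. Then $du_2(v(\xi)) \ne 0$. By \eqref{eqn:Shear}, the length of $dT_2^N v(\xi)$ tends to infinity, while its image under $d\pi$ stays fixed. This vector is proportional to $v(T_2^N\xi)$. So $T_2^N\xi$ is steep for large $N$, and the claim is proved.

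Consequently, the translates of the above neighborhoods cover $G_k$. Take a finite subcover, and let $U$ be the union of the neighborhoods that occur in it.
\end{proof}

\subsection{Equidistribution}
\begin{proof}[Proof of Theorem \ref{thm:Equi}]
Let $p \le 1/2$, and let $\eta$ be a $\mu_{p,K}$-stationary measure on $G_k$. If $\gamma$ is a product of $l$ foldings, then $\eta \ge (2n)^{-l}\gamma_*\eta$. So for the set $U$ of Lemma \ref{lem:Gain} we have
\[
\eta(U) \ge b,
\]
where $b > 0$ does not depend on $\eta$, $p$, or $K$. Let $C$ be an upper bound for all $|c(F_j, \xi)|$, and choose $\epsilon > 0$ with $\epsilon(1 + C) \le b\delta/2$.

There are $t > 0$ and $p_0 > 0$ such that, for $p < p_0$ and any $K$, every $\mu_{p,K}$-stationary measure on $Q$ gives mass at most $\epsilon$ to the set $\{\operatorname{dist}(r, \Theta) < t\}$. Indeed, otherwise we let $t$ and $p$ tend to zero and pass to a weak limit. The limit is $\mu_0$-stationary and gives mass at least $\epsilon$ to the thin set $\{r \in \Theta\}$. This contradicts Lemma \ref{lem:Thin}.

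Fix $0 < p < p_0$ and let $K$ be large. The function $\E\, c(g_K, \cdot)$ is at least $\delta K$ on $U$. It is at least $-\epsilon K$ where $\operatorname{dist}(r,\Theta) \ge t$, by Lemma \ref{lem:NoLoss}, and at least $-CK$ everywhere. Hence the drift of $\eta$ is at least
\[
-C + pK(b\delta - \epsilon - \epsilon C) \ge -C + \frac{pKb\delta}2,
\]
which is positive for large $K$. We choose $p_0$ and $K_0$ so that this holds for all $k = 1, \ldots, d-1$.

Let now $\nu$ be an ergodic $\mu_{p,K}$-stationary measure on $Q$. An invariant measurable subbundle of rank $k$, $1 \le k \le d-1$, lifts $\nu$ to a stationary measure on $G_k$. The drift of the lift is the sum of the Lyapunov exponents on the subbundle, so this sum is positive. On the whole tangent bundle the sum is zero, as $m$ is preserved. By Theorem \ref{thm:BEFR} the measure $\nu$ is invariant, and by Theorem \ref{thm:Measures} it equals $m$.

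Finally, for every initial polygon, almost surely all limit points of the empirical measures are stationary \cite{Bre60}. Therefore the empirical measures converge to $m$.
\end{proof}

\section{Open questions}
\begin{prb}
Does every non-periodic polygon equidistribute under the uniform rule $\mu_0$?
\end{prb}
By Theorems \ref{thm:Measures} and \ref{thm:BEFR}, in the absence of periodic polygons the only possible obstruction is an invariant measurable subbundle whose volume is contracted on average. For $n=5$ it is excluded by Theorem \ref{thm:CD}.

\begin{prb}
List the periodic polygons other than the Dixon polygons. Is the size of their orbits bounded in terms of $n$ alone?
\end{prb}
Such a list would take the place of the periodicity condition for quadrilaterals in \cite{Izm}.

\begin{prb}
Determine all porisms for foldings of spherical and hyperbolic polygons.
\end{prb}
Dixon polygons exist in both geometries, but the proof of Lemma \ref{lem:Chain} is specific to the euclidean plane.

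\end{document}
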